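\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\aA}{\mathbb A}
\newcommand{\gm}{\mathbb G_m}
\newcommand{\calo}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\T}{\mathcal T}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\tw}{{(1)}}
\newcommand{\eend}{\mathcal{E}\!\mathit{nd}}
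\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\title{Derived equivalences for\\ compound symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

This paper is about the conjecture of Bondal, Orlov and Kawamata
\cite{BO,Ka} that two crepant resolutions of a variety $Y$ have
equivalent derived categories. We begin by recalling two theorems in
which the hypothesis concerns only the singularities of $Y$.

The first is about threefold flops. Bridgeland \cite{Br} proved that
they are derived equivalences, and Van den Bergh \cite{V} explained
this by constructing a tilting bundle on each side. The singularities
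here are {\em compound Du Val}: they have a hyperplane section with a Du
Val singularity. The construction works in any dimension, provided that
the fibers of the resolution are curves.

The second is due to Kaledin \cite{K1}. Here the fibers may have any
dimension, but the resolution must be symplectic. The tilting bundle
comes from a quantization in characteristic $p$, which is an Azumaya
algebra over its center. This method originates in the work of
Bezrukavnikov and Kaledin \cite{BK2,BK3}. Many other flops can be treated
by variation of GIT, see e.g.\ \cite{HS}, when a suitable quotient
presentation is given.

Du Val singularities are exactly the symplectic singularities of
dimension $2$. So let us call a singularity {\em compound symplectic} if
some regular sequence cuts it down to a symplectic singularity. We prove
that, locally on the base, every projective crepant resolution of such a
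singularity has a tilting bundle, and that any two of them are derived
equivalent. This contains Kaledin's theorems and the local form of the
theorem on threefold flops. Neither the fibers nor the length of the
regular sequence are restricted, and $Y$ is not assumed to carry a
Poisson structure or a group action.

Tilting bundles deform, so it is enough to find one on the section $X_0$
of the resolution $X$. The difficulty is that $X_0$ is singular; this
happens already for threefold flops of length $2$. On a singular
symplectic variety, quantization gives only a Cohen--Macaulay sheaf of
algebras, as in Losev's work on symplectic quotients \cite{L3}. Our main
point is that for the right choice of period, this sheaf is Azumaya at
every complete intersection point. In codimension at most $3$ this follows
from self-duality and the fact that $p$ is odd. In higher codimension it
follows from purity theorems of \v{C}esnavi\v{c}ius \cite{C} and
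\v{C}esnavi\v{c}ius--Scholze \cite{CS}. For partial Springer resolutions,
the phenomenon is known from the singular localization theorem of
Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR}. We also rely on the
recent proof \cite{XZ} of Kaledin's conjecture that symplectic
singularities are conical.

Section~\ref{stat} contains the statements and Section~\ref{prel} the
geometric preliminaries. Section~\ref{quant} treats quantization in
characteristic $0$ and replaces the estimates of \cite{K1} by a short
finiteness argument. The tilting bundle is constructed in
Section~\ref{proofs}. In Section~\ref{add} we compare two resolutions and
give examples.

Two limitations should be stated. As in \cite{K1}, the results are
\'etale local on $Y$. And we do not settle the conjecture for arbitrary
flops.

\section{Statements.}\label{stat}

Varieties are over $\C$ unless we say otherwise. Following Beauville, a
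normal variety is {\em symplectic} if its smooth locus has a symplectic
form which extends to a regular $2$-form on a resolution.

\begin{defn}
A variety $Y$ is {\em compound symplectic} at a closed point $y$ if there
is a regular sequence $f_1,\dots,f_r$, $r\geq0$, in the maximal ideal of
$y$ whose zero scheme $Y_0$ is a symplectic variety near $y$.
\end{defn}

Rational Gorenstein singularities deform, so $Y$ is then Gorenstein and
canonical near $y$. We shrink $Y$ so that it is affine and has these
properties everywhere. We write $\dim Y_0=2n$ and discard the trivial
case $n=0$.

A {\em crepant model} of $Y$ is a projective birational morphism
$\pi:X\to Y$ with $X$ normal and $K_X=\pi^*K_Y$. A {\em tilting
generator} on $X$ is a vector bundle $\E$ such that $\Ext^i(\E,\E)=0$ for
$i>0$, and $\RHom(\E,\F)\neq0$ for every non-zero $\F\in D_{qc}(X)$. It
gives an equivalence between $D^b_{coh}(X)$ and the bounded derived
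category of finitely generated $\End(\E)$-modules.

\begin{theorem}\label{main}
Let $Y$ be compound symplectic at $y$, and let $X$ be a crepant model of
$Y$ which is smooth or, more generally, a local complete intersection.
Then $y$ has an \'etale neighborhood $Y'\to Y$ such that $X\times_YY'$
has a tilting generator.
\end{theorem}

When $X$ is smooth, $\End(\E)$ is a non-commutative crepant resolution of
$Y'$. The case $r=0$ of the theorem extends \cite[Theorem 1.4]{K1} to
partial resolutions with complete intersection singularities.

\begin{theorem}\label{equiv}
Let $Y$ be compound symplectic at $y$, and let $X$, $X'$ be smooth crepant
models of $Y$. Then $y$ has an \'etale neighborhood $Y'\to Y$ such that
$$
D^b_{coh}(X\times_YY')\cong D^b_{coh}(X'\times_YY').
$$
\end{theorem}

\section{Preliminaries.}\label{prel}

\subsection{Sections and cones.}

\begin{lemma}\label{slice}
Let $X$ be a crepant model of $Y$. Over a neighborhood of $y$, the
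sequence $f_1,\dots,f_r$ is regular on $X$, and $X_0=X\times_YY_0$ is a
crepant model of $Y_0$.
\end{lemma}

\begin{proof}
By induction it suffices to cut by $f_1$. The Cartier divisor
$Y_1=\{f_1=0\}$ has canonical singularities, so $(Y,Y_1)$ is plt by
inversion of adjunction \cite[5.50]{KM}. An exceptional divisor of $X$ on
which $f_1$ vanishes would have discrepancy at most $-1$ for this pair.
Hence $X_1=\pi^*Y_1$ is the strict transform of $Y_1$. The pair $(X,X_1)$
is plt, so $X_1$ is normal \cite[5.51]{KM}. It is crepant over $Y_1$ by
adjunction.
\end{proof}

A {\em symplectic cone} is an affine symplectic variety $C$ with a
positive grading on $\calo(C)$ for which the symplectic form $\omega$ is
homogeneous of some weight $d>0$. We denote its vertex by $o$. By
\cite{XZ}, every symplectic singularity is formally isomorphic to the
vertex of a symplectic cone. By Artin approximation \cite{A}, we may
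therefore fix a cone $C$ and a common \'etale neighborhood of $(Y_0,y)$
and $(C,o)$.

We recall some facts from \cite{K2,N1,N2}. The cone $C$ has finitely many
symplectic leaves. A $\gm$-equivariant crepant model $Z$ of $C$ has an
equivariant $\Q$-factorial terminalization $\wt Z\to Z$. The variety
$\wt Z$ is Cohen--Macaulay, and its smooth locus $U$ is symplectic with
complement of codimension at least $4$. In particular,
\begin{equation}\label{van}
H^0(U,\calo)=\calo(C),\qquad H^1(U,\calo)=H^2(U,\calo)=0.
\end{equation}
On an open set $Z^\circ\subset Z$ with complement of codimension at least
$4$, the singularities of $Z$ are locally products of a Du Val singularity
and a smooth germ. Over $Z^\circ$ the map $\wt Z\to Z$ is the minimal
resolution. All this applies in particular to $Z=C$.

\begin{lemma}\label{cone}
After shrinking the common \'etale neighborhood, $X_0$ becomes isomorphic
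to an equivariant crepant model $Z$ of $C$, and a given line bundle on
$X_0$ comes from an equivariant line bundle on $Z$.
\end{lemma}

\begin{proof}
We adapt the proof of \cite[Theorem 1.8]{K1}. It suffices to work over the
completion $\wh C$ at $o$. Let $L$ be an ample line bundle on $X_0$ whose
section ring is generated in degree $1$. Take any equivariant
terminalization of $C$, and let $\wh U$ be the base change of its smooth
locus to $\wh C$. Every divisor of $X_0$ appears on the terminalization.
So the rational pullback of $L$ is a line bundle $L_U$ on $\wh U$ with the
same section ring.

By \eqref{van}, the Euler vector field $\xi$ lifts to $L_U$. The finite
module $M=H^0(\wh U,L_U^{-1})$ contains an eigenvector $s$ of $\xi$.
Indeed, let $c$ be an eigenvalue on $M/\mathfrak mM$. Since weights are
positive, $\xi-c$ is invertible on $\mathfrak m^lM$ for $l\gg0$, so an
eigenvector in $M/\mathfrak m^lM$ lifts. The ideal $sH^0(L_U)$ is stable
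under $\xi$, hence is the completion of a homogeneous ideal $I$.

Let $Z$ be the blow-up of $I$. Over $\wh C$ it agrees with $X_0$, and
$\calo(1)$ agrees with $L$. It is normal and crepant near the central
fiber, hence everywhere by equivariance. For the same reason it does not
depend on $L$. Every line bundle is a ratio of two such $L$.
\end{proof}

If $X$ is a local complete intersection, then so are $X_0$ and $Z$.

\subsection{Weights.}

\begin{lemma}\label{weights}
The weights of $H^0(C^{reg},\Omega^i)$ and of $H^0(U,\Omega^i)$ are
positive for $i\geq1$. The weights of $H^1(U,\Omega^1)$ are non-negative.
\end{lemma}

\begin{proof}
Take an equivariant log resolution $g:W\to\wt Z$ which is an isomorphism
over $U$, with reduced exceptional divisor $E=\bigcup E_j$. Stratify $W$
by the attracting sets of the components of its fixed locus.

A form on $C^{reg}$ extends to $W$ by \cite{GKKP}. On the open stratum,
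forms have non-negative weights, and a form of weight $0$ is pulled back
from the fixed component. This component is rationally dominated by
$\Proj\calo(C)$, which is of Fano type and so is rationally connected
\cite{Zh}. Hence it has no non-zero $i$-forms. This proves the first
claim.

By Steenbrink vanishing \cite{St}, the complex
$Rg_*\Omega^{2n-1}_W(\log E)(-E)$ lies in degrees $0$ and $1$. Its dual with
respect to $\omega_{\wt Z}$ is $Rg_*\Omega^1_W(\log E)$. The local
cohomology of $\omega_{\wt Z}$ along $\wt Z\setminus U$ lies in degrees
$\geq4$, so that of this dual lies in degrees $\geq3$. Thus
$H^1(U,\Omega^1)=H^1(W,\Omega^1(\log E))$.

By the residue sequence, it remains to consider $H^1(W,\Omega^1)$ and
$H^1(E_j,\calo)$. We argue as in \cite{T}. The local cohomology of
$\Omega^1_W$ along a stratum $S$ with normal bundle $N$ is computed by the
cohomology of $\Omega^1_W|_S\otimes\operatorname{Sym}N\otimes\det N$ on
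$S$. Functions on $S$ have non-negative weights, $N$ has positive weights,
and the negative weights of $\Omega^1_W|_S$ are those of $N^*$. So all the
weights that occur are non-negative. The same argument applies to
$\calo_{E_j}$.
\end{proof}

Any finite amount of data is defined over a finitely generated subring
$O\subset\C$, which we take to be smooth over $\Z$. A {\em general
reduction} is the base change along a map $O\to k=\overline{\mathbb F}_p$,
where $O$ has first been enlarged as much as is needed. In particular, $p$
exceeds any number fixed in advance. We indicate the reduction by a
subscript $k$.

\begin{lemma}\label{basechange}
Let $\F$ be an equivariant vector bundle on $U$, and let $q\leq2$. Then
$H^q(U,\F)$ is a finite graded $\calo(C)$-module, and its formation
commutes with general reduction.
\end{lemma}

\begin{proof}
Let $j:U\to\wt Z$ be the inclusion and $S$ its complement. The complex
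$\G=\tau_{\leq2}Rj_*\F$ has coherent cohomology by \cite[VIII.2.3]{SGA},
and $\mathcal H^i_S(\G)=0$ for $i\leq3$. The last condition is equivalent
to the vanishing of $\mathcal E\!xt^i(\calo_S,\G)$ for $i\leq3$, so it
persists in a general reduction. Hence $H^q(U,\F)=H^q(\wt Z,\G)$ both over
$\C$ and over $k$. For the right-hand side both claims are standard.
\end{proof}

\subsection{Fibers of dimension one.}

\begin{lemma}\label{curves}
Let $V$ be projective over an excellent strictly Henselian local ring, with
$H^1(V,\calo)=0$. Assume that the reduced components
$\Gamma_1,\dots,\Gamma_s$ of the closed fiber $F$ are projective lines.
Then:
\begin{enumerate}
\item[(i)] the degrees on the $\Gamma_i$ identify $\Pic V$ with $\Z^s$;
\item[(ii)] every Azumaya algebra on $V$ splits;
\item[(iii)] a vector bundle $\E$ with $H^1(V,\eend\,\E)=0$ is determined by
its rank and its degrees on the $\Gamma_i$.
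\end{enumerate}
\end{lemma}

\begin{proof}
By approximation we may assume that the base is complete. Coherent sheaves
on $V$ have no $H^2$, so $H^1$ is right exact. In particular, if a bundle
$\F$ satisfies $H^1(F,\F|_F)=0$, then $H^1(\F)=H^1(\mathfrak m\F)=0$, and
sections lift from $F$ to $V$. Claims (i) and (ii) hold on $F$ (for (ii)
see \cite[5.8]{Gr}), and they pass to $V$ by this remark and the vanishing
of obstructions.

For (iii), it likewise suffices to compare two such bundles on $F$. After a
common twist, both are extensions of their common determinant by a trivial
bundle. These extensions form an affine space. A rigid bundle which occurs
in this family occurs on a dense open subset, so the two bundles are
isomorphic.
\end{proof}

An Azumaya algebra of degree $N$ on a projective line thus has a {\em type}
in $\Z/N$, namely the degree of a splitting bundle. The type is locally
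constant in families. It changes sign when we pass to the opposite algebra.

\section{Quantization.}\label{quant}

\subsection{Periods.}

A {\em graded quantization} of $U$ is a $\gm$-equivariant sheaf $\D$ of
flat complete $\C[[h]]$-algebras, with $h$ of weight $d$, such that
$\D/h=\calo_U$ and $[f,g]\equiv h\{f,g\}\bmod h^2$. For such sheaves,
$\Gamma$ denotes the span of the homogeneous global sections. By
\eqref{van}, an equivariant line bundle $L$ deforms to a graded right
$\D$-module $\D(L)$, uniquely up to isomorphism. We need four known facts.

\begin{enumerate}
\item[(Q1)] Graded quantizations $\D_\lambda$ of $U$ are classified by their
periods $\lambda\in H^2(U,\C)$. The quantization $\D_0$ has a graded
anti-automorphism $\tau$ with $\tau(h)=-h$ and $\tau\equiv\mathrm{id}\bmod h$
\cite{BK1,L1,L2}.

\item[(Q2)] We have $\eend\,\D_\lambda(L)\cong\D_{\lambda+c_1(L)}$
\cite[Proposition 5.2]{BPW}, \cite[\S5.1]{LMM}. This fixes our normalization
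of periods.

\item[(Q3)] Restriction to $C^{reg}$ and to resolved transversal slices gives
$H^2(U,\C)=H^2(C^{reg},\C)\oplus\bigoplus_S\mathfrak h_S$. Here $S$ runs over
the leaves of codimension $2$, and $\mathfrak h_S$ is the
monodromy-invariant part of the Cartan space of the Du Val singularity along
$S$. The monodromy-invariant parts of the Weyl groups of these singularities
form the Namikawa Weyl group $\mathsf W$. As a graded deformation of
$\calo(C)$, the algebra $\Gamma(\D_\lambda)$ depends only on the orbit
$\mathsf W\lambda$, and not on the terminalization
\cite[\S\S2--3]{L2}.

\item[(Q4)] An equivariant line bundle $L$ on $\wt Z$ defines the {\em
twistor deformation} $\mathfrak Z\to\Spec\C[t]$, with $t$ of weight $d$. It
is an equivariant Poisson deformation of $\wt Z$, and a crepant model of an
affine deformation $\mathfrak C$ of $C$. The bundle $L$ extends to a bundle
$\LL$, and the symplectic form on $\mathfrak Z_t^{reg}$ has class
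$tc_1(\LL)$ \cite{N2,N3}. The relative smooth locus $\mathfrak U$ has a
graded quantization $\mathfrak D$ over $\C[t]$ with
$\mathfrak D/(t-ah)\cong\D_{ac_1(L)}$ for $a\in\C$, up to a choice of sign
which plays no role below \cite{BK1,L1,L2}.
\end{enumerate}

\subsection{Generic twists.}

Fix an equivariant line bundle $L$ on $\wt Z$, and put $\PP_a=\D_0(L^a)$ for
$a\in\Z$. For smooth $\wt Z$ and ample $L$, statements of the following kind
appear in \cite[\S5]{BPW}.

\begin{prop}\label{generic}
Fix $j\in\Z$. For all but finitely many $a\in\Z$ there are finitely many
homogeneous maps $u_i:\PP_a\to\PP_{a+j}$, $v_i:\PP_{a+j}\to\PP_a$ such that
$\sum u_iv_i$ is a power of $h$.
\end{prop}

\begin{proof}
We first show that for $t\neq0$, the bundle $\LL$ has degree $0$ on every
complete curve in $\mathfrak Z_t$ (compare \cite[\S2.1]{K1}). On a resolution
of $\mathfrak Z_t$, the class $[\omega_t]-tc_1(\LL)$ is a combination of
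exceptional divisors. It vanishes on the contracted curves, so it is zero by
the negativity lemma. A holomorphic $2$-form vanishes on any curve, and the
claim follows.

By the base point free theorem, $\LL$ is therefore pulled back from
$\mathfrak C$ over $t\neq0$. So the finite $\calo(\mathfrak C)$-modules
$H^1(\mathfrak U,\LL^{\pm j})=H^1(\mathfrak Z,\LL^{\pm j})$ are killed by a
power of $t$. Moreover, the ideal $H^0(\LL^j)\cdot H^0(\LL^{-j})$ contains a
power of $t$.

Let $\mathfrak M$ be either $\mathfrak D(\LL^j)$ or its $\mathfrak D$-dual.
Let $Z_l\subset H^0(\mathfrak M/h)$ consist of the sections that lift modulo
$h^l$. Let $B_{l+1}\subset H^1(\mathfrak M/h)$ be the image of the connecting
map from $H^0(\mathfrak M/h^l)$. These are $\calo(\mathfrak C)$-modules, the
$B_l$ increase, and $Z_l/Z_{l+1}\cong B_{l+1}/B_l$. Hence the $Z_l$
stabilize, and $Z_1/\bigcap Z_l$ is killed by a power of $t$. Since weight
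spaces are finite-dimensional, homogeneous elements of $\bigcap Z_l$ lift to
$\Gamma(\mathfrak M)$.

Now let $A=\Gamma(\eend\,\mathfrak D(\LL^j))$, a graded deformation of
$\calo(\mathfrak C)$. Let $J\subset A$ be the two-sided ideal spanned by the
maps that factor through $\mathfrak D$, and let $Q$ be the quotient of $A/J$
by its $h$-torsion. By the above, $Q/h$ is a Poisson quotient of
$\calo(\mathfrak C)/t^l$ for some $l$.

We claim that the Poisson center of $Q/h$ is finite-dimensional. In
characteristic $0$, associated primes are stable under derivations. So $Q/h$
has a finite filtration by Poisson ideals, in which each quotient is a
torsion-free module over $\calo(C)/\mathfrak p$ for a Poisson prime
$\mathfrak p$. This prime defines the closure of a leaf, so every rational
function on $V(\mathfrak p)$ killed by all Hamiltonian fields is constant.
Consequently, invariant elements of the quotient that are independent over
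$\C$ are independent over $\calo(C)/\mathfrak p$. Their number is bounded by
the rank, which proves the claim.

The center of $Q$, taken modulo $h$, embeds into the Poisson center of $Q/h$.
By the graded Nakayama lemma, it is finite over $\C[h]$. It contains $t$, so
$J$ contains a non-zero homogeneous polynomial $b(t,h)$. Choose $a$ with
$b(a,1)\neq0$ and set $t=ah$. Then $\mathfrak D$ becomes $\eend\,\PP_a$, by
(Q2) and (Q4). Under the Morita equivalence with $\D_0$, the modules
$\mathfrak D$ and $\mathfrak D(\LL^j)$ become $\PP_a$ and $\PP_{a+j}$. The
relation $b\in J$ now gives the required maps.
\end{proof}

\section{Proofs.}\label{proofs}

We call an Azumaya algebra $\B$ {\em generating} if $R\Gamma(\F)\neq0$ for
every non-zero $\F$ in the derived category of quasicoherent $\B$-modules.
Most of this section is devoted to the following statement.

\begin{prop}\label{charp}
Let $Z$ be an equivariant crepant model of $C$ which is a local complete
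intersection. Let $L$ be an equivariant line bundle on $Z$, and let $a\in\Z$.
In a general reduction there is an Azumaya algebra $\B=\B(Z,L,a)$ of degree
$p^n$ on $Z_k$ with the following properties.
\begin{enumerate}
\item[(i)] $H^i(\B)=0$ for $i>0$. The $\calo(C_k)$-modules $H^0(\B)$ and
$H^0(\B)/\calo(C_k)$ are maximal Cohen--Macaulay.
\item[(ii)] On a component $\Gamma$ of the fiber over a general point of a
leaf of codimension $2$ in $C_k$, the algebra $\B$ has type
$ap^{n-1}\deg L|_\Gamma$.
\item[(iii)] If $L$ is very ample and $a$ avoids a finite set depending only
on $Z$ and $L$, then $\B$ is generating.
\item[(iv)] If $(Z',L')$ is a second such pair and
$c_1(L')\in\mathsf Wc_1(L)$, then $H^0(\B(Z,L,a))\cong H^0(\B(Z',L',a))$ as
$\calo(C_k)$-algebras.
\end{enumerate}
\end{prop}

\subsection{Reduction.}\label{red}

Choose a terminalization $\wt Z\to Z$ and pull $L$ back to its smooth locus
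$U$. A quantization involves infinitely many denominators. We therefore reduce
only a truncation modulo $h^l$, and extend it again over $k$.

In any characteristic, the Hochschild cohomology sheaves of a smooth variety
are the exterior powers of its tangent bundle $\T$. So the obstructions to
extending a graded quantization from order $h^i$ to order $h^{i+1}$, and to
extending an isomorphism of quantizations, lie in the parts of weight $-id$ of
the groups
$$
H^q(U_k,\Lambda^s\T),\qquad s\geq1,\quad q+s\leq3.
$$
By Lemma~\ref{basechange}, these parts vanish once $i$ exceeds a bound
independent of $p$. If $l$ is large, we thus obtain a graded quantization $\D$
of $U_k$ with an anti-automorphism $\tau$ as in (Q1). Modulo $h^l$, it is the
reduction of $\D_0$. We again write $\PP_i=\D(L^i)$.

Any fixed finite set of identities given by Proposition~\ref{generic} can be
carried over to $k$ in the same way. Indeed, for large $l$ the obstructions to
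extending $u_i$ and $v_i$ lie in vanishing weight spaces of
$H^1(U_k,L^{\pm j})$. The error in the identity is then divisible by $h^l$ and
has weight less than $ld$, so it is zero.

\subsection{The center.}

Write $U^\tw$ for the Frobenius twist of $U_k$, so that
$\calo_{U^\tw}=\calo^p\subset\calo_{U_k}$. Weights on $U^\tw$ refer to its own
grading: a function of weight $w$ on $U^\tw$ has weight $pw$ on $U_k$. The
next lemma says that $\D$ is Frobenius-constant, a notion introduced in
\cite{BK2,BK3}. We prove it directly, since $H^3(U,\calo)$ need not vanish.

\begin{lemma}\label{center}
The center $\ZZ$ of $\D$ is isomorphic to $\calo_{U^\tw}[[h]]$, by a unique
graded $k[[h]]$-algebra isomorphism which is the identity modulo $h$. The
algebra $\D[h^{-1}]$ is Azumaya of degree $p^n$ over $\ZZ[h^{-1}]$.
\end{lemma}

\begin{proof}
We work on invariant affine open sets. Let $\ZZ_m\subset\D$ consist of the
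elements which are central modulo $h^m$. For $m\geq2$ they reduce to elements
of $\calo^p$. The map $\ZZ_p\to\calo^p$ is onto, since
$\ad(\wt g^{\,p})=(\ad\wt g)^p$ for any lift $\wt g$ of a function $g$.

Suppose that $\ZZ_m\to\calo^p$ is onto for some $m\geq p$. For a lift
$\wt z\in\ZZ_m$ of $z\in\calo^p$, the derivation $D=h^{-m}\ad\wt z$ reduces to
a Poisson vector field $\delta$. Let $\beta$ be the closed $1$-form with
$\beta(H_g)=\delta(g)$, where $H_g=\{g,-\}$. Any other lift differs from
$\wt z$ by an element of $h\ZZ_m+h^{m-1}\D$, and this changes $\beta$ by an
exact form. Applying the Cartier operator $\mathsf C$, we get a derivation
$z\mapsto\mathsf C\beta$, that is, an endomorphism $\theta$ of
$\Omega^1_{U^\tw}$. If $\theta=0$, we can move $\wt z$ into $\ZZ_{m+1}$ by
adding an element of $h^{m-1}\D$.

The weight of $\theta$ is $-(m-1)d/p$. So $\theta=0$ unless $p$ divides $m-1$,
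and we may assume that $m\geq p+1$. For every $g$ we then have
$H_g^p=H_{g'}$ for some function $g'$, and the element
$s(g)=\wt g^{\,p}-h^{p-1}\wt g'$ lies in $\ZZ_{p+1}$. Modulo $h^p$, every
element of $\ZZ_{p+1}$ has the form $\sum h^is(g_i)$. Since
$D(\wt g^{\,p})=(\ad\wt g)^{p-1}(D\wt g)$, a lift $\wt w\in\ZZ_m$ of $w=g^p$
satisfies
$$
[\wt z,\wt w]\equiv
h^{m+p-1}\bigl(H_g^{p-1}(\beta(H_g))-\beta(H_g^p)\bigr)\mod h^{m+p}.
$$
By Cartier's formula, the bracketed expression is
$-\langle\theta(dz),H_w\rangle$, where $H_w$ is now the Hamiltonian field on
$U^\tw$. The commutator is skew, so $\theta$ corresponds under $\omega$ to a
$2$-form. Its weight is $d-(m-1)d/p\leq0$. By Lemmas~\ref{weights} and
\ref{basechange}, it vanishes. Passing to the limit over $m$, we see that
$\ZZ$ is a flat graded deformation of $\calo_{U^\tw}$.

We trivialize this deformation order by order. At order $h^i$, the obstruction
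and the ambiguity lie in the parts of weight $-id/p$ of $H^1(U^\tw,\T)$ and
$H^0(U^\tw,\T)$ respectively. These parts are zero unless $p$ divides $i$. The
isomorphism $\T\cong\Omega^1$ raises weights by $d$. By Lemmas~\ref{weights}
and \ref{basechange}, there is therefore no ambiguity, and the only possible
obstruction is at $i=p$. This obstruction is preserved by $\tau$, which sends
$h^p$ to $-h^p$. So it vanishes too.

Finally, $\D$ is locally free of rank $p^{2n}$ over $\ZZ$. Functions and
Hamiltonian fields generate the algebra $\eend_{\calo^p}(\calo)$. By the
Nakayama lemma, left multiplications and the operators $h^{-1}\ad\wt g$
generate $\eend_\ZZ(\D)$. Hence $\D\otimes_\ZZ\D^{opp}\to\eend_\ZZ(\D)$
becomes onto, and so bijective, after inverting $h$.
\end{proof}

By uniqueness, $\tau$ is $\calo_{U^\tw}$-linear. Since $k$ is perfect, we can
and will identify each Frobenius twist with the original scheme. Then $\D$ is a
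deformation of the $\calo$-algebra $\mathsf{Fr}_*\calo$.

The first derived direct image of $\calo_{U_k}$ vanishes on $\wt Z_k$ and on
$Z_k$. Hence the direct images of $\D$ are flat graded deformations of
$\mathsf{Fr}_*\calo$ on these varieties. By the graded form of Grothendieck's
existence theorem, they algebraize to equivariant coherent algebras $\wt\A$ on
$\wt Z_k\times\aA^1$ and $\A$ on $Z_k\times\aA^1$, where $h$ is the coordinate
on $\aA^1$. The modules $\PP_i$ algebraize as well, and we keep their names.

Every non-empty closed invariant subset of these products meets the divisor
$h=0$. So an open invariant condition that holds along $h=0$ holds everywhere.
For example, $\A$ and $\wt\A$ are Cohen--Macaulay, and the $\PP_i$ are locally
projective generators over them. Likewise $\wt\A$ has no higher direct images
on $Z_k\times\aA^1$.

\subsection{Purity.}

We use two theorems about a local complete intersection ring $R$ of dimension
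at least $4$, with punctured spectrum $R^\circ$.
\begin{enumerate}
\item[(P1)] Restriction $\Br(R)\to\Br(R^\circ)$ is bijective \cite{CS}.
\item[(P2)] A vector bundle $\mathcal V$ on $R^\circ$ is free if
$H^0(R^\circ,\eend\,\mathcal V)$ has depth at least $4$. This was conjectured
by Dao and proved in \cite{C}.
\end{enumerate}

\begin{lemma}\label{azumaya}
The restriction $\A_1$ of $\A$ to $h=1$ is an Azumaya algebra on $Z_k$.
\end{lemma}

\begin{proof}
Let $N$ be the closure of the locus in $\wt Z_k\times\gm$ where $\wt\A$ is not
Azumaya. By Lemma~\ref{center}, $N$ meets $h=0$ only outside $U_k$. Every
component of $N$ meets $h=0$, so $\dim N\leq2n-3$. By equivariance, the fiber
$N_1$ over $h=1$ has dimension at most $2n-4$.

Consider an irreducible family of components $\Gamma$ of the one-dimensional
fibers of $\wt Z_k$ over $Z_k^\circ$, or over $C_k^\circ$. The pairs
$(\Gamma,h)$ with $h\neq0$ and $\Gamma\times\{h\}$ disjoint from $N$ form an
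irreducible variety. So the type $e\in\Z/p^n$ of $\wt\A$ on these curves is
constant. The anti-automorphism $\tau$ gives $e=-e$, and $p$ is odd. Therefore
\begin{equation}\label{type}
e=0.
\end{equation}

Let $z\in Z_k^\circ$ lie outside the image of $N_1$. By \eqref{type} and
Lemma~\ref{curves}, the algebra $\wt\A_1$ is a matrix algebra over the strict
Henselization at $z$. The same then holds for its direct image $\A_1$. Thus
$\A_1$ is Azumaya outside a closed subset of codimension at least $4$.

Suppose that $\A_1$ is not Azumaya everywhere. Let $R$ be the strict
Henselization of $Z_k$ at a generic point of the bad locus. It is a complete
intersection of dimension at least $4$. By (P1), we have
$\A_1|_{R^\circ}\cong\eend\,\mathcal V$ for a bundle $\mathcal V$. As $\A_1$ is
Cohen--Macaulay, $H^0(R^\circ,\eend\,\mathcal V)=\A_1\otimes R$ has depth
$\dim R$. By (P2), $\mathcal V$ is free. So $\A_1\otimes R$ is a matrix
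algebra, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{charp}]
Let $\B$ be the restriction of $\eend_\A(\PP_a)$ to $h=1$. By
Lemma~\ref{azumaya}, it is an Azumaya algebra of degree $p^n$.

(i) The algebra $\eend_\A(\PP_a)$ is a flat graded deformation of
$\mathsf{Fr}_*\calo_{Z_k}$, so it has no higher cohomology. Its ring of sections
$A$ is a flat graded deformation of $\mathsf{Fr}_*\calo(C_k)$. Since $C$ has
rational Gorenstein singularities, $C_k$ is Frobenius split \cite{H}. So both
$\mathsf{Fr}_*\calo(C_k)$ and its quotient by $\calo(C_k)$ are maximal
Cohen--Macaulay. These properties pass to $h=1$.

(ii) We compute on the strict transform of $\Gamma$ in $U_k$. There we can write
$\wt\A_1=\eend\,\E_0$ and $\PP_a=\E_a\otimes\E_0^*$, so that $\B=\eend\,\E_a$.
By \eqref{type} we may take $\deg\E_0=0$. The bundle $\PP_a$ is a deformation
of $\mathsf{Fr}_*L^a$. The norm of $L$ under the Frobenius map is
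$L^{p^{2n-1}}$, and $\mathsf{Fr}_*\calo$ has degree $0$ because it deforms to an
Azumaya algebra. Hence $p^n\deg\E_a=ap^{2n-1}\deg L|_\Gamma$.

(iii) In characteristic $0$, choose equivariant exact sequences on $Z$
$$
0\to\K_s\to(L^{-m_s})^{\oplus b_s}\to\K_{s-1}\to0,\qquad 1\leq s\leq2n+1,
$$
with $\K_0=\calo$, $m_s>0$ and $H^1(\K_{s-1}\otimes L^{m_s})=0$; shifts of
grading are allowed. Put $m=\max m_s$. We require Proposition~\ref{generic} to
hold for $a$ and for $1\leq j\leq m$, and then we reduce. At $h=1$, the modules
$\PP_{a+1},\dots,\PP_{a+m}$ are then summands of sums of copies of $\PP_a$.

Twist the sequences by $L^i$, for any $i$. By the vanishing of $H^1$, the
surjections lift one after another to maps of $\A$-modules. At $h=1$ we get a
complex of $2n+1$ sums of modules $\PP_{i-m_s}$. Its only cohomology is $\PP_i$
at one end and a module $\K$ at the other. Since $\PP_i$ is locally projective
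and $\dim Z_k=2n$, we have $\Ext^{2n+1}(\PP_i,\K)=0$. So $\PP_i$ is a direct
summand of the complex.

By induction, all $\PP_i$ with $i\geq a$ lie in the thick subcategory generated
by $\PP_a$. Uniqueness of deformations gives $\PP_{a+pj}\cong\PP_a\otimes L^j$.
Therefore $\B\otimes L^j$ lies in the thick subcategory generated by $\B$ for
all $j\geq0$. These powers of a very ample bundle generate $D_{qc}(Z_k)$, so
$\B$ is generating.

(iv) Let $A$, $A'$ be the two rings of sections, as in (i). By (Q2) and (Q3),
their counterparts over $\C$ are isomorphic graded deformations of $\calo(C)$.
We may therefore assume that $A/h^l\cong A'/h^l$, with $l$ as in
Subsection~\ref{red}. The algebra $A$ is presented over $k[h]$ by lifts of the
generators and relations of $\calo(C_k)$, including the commutation relations.
Their weights are bounded independently of $p$. If $l$ was taken large enough,
the isomorphism thus lifts to $A\cong A'$.

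Both algebras are finite and torsion-free over the normal ring $\calo(C_k)[h]$
and generically Azumaya, so this ring is their center. The induced automorphism
of the center is graded, and is the identity modulo $h$. If it were non-trivial,
its leading term would be a derivation of $\calo(C_k)$ of weight at most $-d$.
There are none over $\C$, by Lemma~\ref{weights}, and hence none in a general
reduction. It remains to set $h=1$.
\end{proof}

\subsection{Lifting.}\label{lift}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a very ample $L$ on $X$. Let $Z$ and its line bundle $L$ be given by
Lemma~\ref{cone}, and choose $a$ as in Proposition~\ref{charp}(iii). We include
$X$, $Y$, $y$, the $f_i$ and the common \'etale neighborhood among the data
defined over $O$, and take a general reduction. Since $O$ is smooth over $\Z$,
the map $O\to k$ lifts to an embedding of $O$ into the Witt ring $W(k)$: send
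\'etale coordinates to algebraically independent lifts.

Let $R$ be the completed local ring of $Y_{W(k)}$ at $y_k$, and let $X_R$ be the
base change of $X_{W(k)}$ to $R$. The ideal $I=(p,f_1,\dots,f_r)$ is generated
by a regular sequence, both on $R$ and on $X_R$. It cuts out the base change of
$Z_k$ to the completion of $C_k$ at $o$. On this subscheme we have the Azumaya
algebra $\B$.

The obstructions to lifting $\B$ lie in sums of copies of $H^2(\B/\calo)$. This
group vanishes, because $H^2(\B)=H^3(\calo)=0$. By Grothendieck's existence
theorem, $\B$ lifts to an Azumaya algebra $\B_R$ on $X_R$. It has no higher
cohomology, and $\Lambda=H^0(\B_R)$ satisfies
$\Lambda\otimes^L_RR/I=H^0(\B)$.

The algebra $\B_R$ is generating. Indeed, for $\F=\B_R\otimes L^j$, the cone of
the map $R\Gamma(\F)\otimes^L_\Lambda\B_R\to\F$ is bounded above and has
coherent cohomology. Its derived reduction modulo $I$ is zero, since $\B$ is
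generating. So the cone is zero by the Nakayama lemma and properness. The modules
$\B_R\otimes L^j$ generate the derived category, and hence so does $\B_R$.

The algebraic closure of $W(k)[1/p]$ is isomorphic to $\C$ as an $O$-algebra.
This gives a flat map $R\to\wh\calo_{Y,y}$. Pulling back, we get a generating
Azumaya algebra of degree $p^n$ with no higher cohomology on
$\wh X=X\times_Y\Spec\wh\calo_{Y,y}$.

This algebra splits. Let $F\subset X$ be the fiber over $y$. We may assume that
$H^3(F,\Z)$ has no $p$-torsion, so that $H^2(\wh X,\mu_p)=H^2(F,\Z)/p$ by proper
base change. Since $R^2\pi_*\calo_X=0$, the exponential sequence shows that
$\Pic\wh X\to H^2(F,\Z)$ is onto. By the Kummer sequence, $\Br(\wh X)$ has no
$p$-torsion. So our algebra is $\eend\,\E$, and $\E$ is a tilting generator on
$\wh X$.

Finally, we pass to an \'etale neighborhood by approximation \cite{A}, as in
\cite[\S4.2]{K1}. Generation means that finitely many powers of $L$ are obtained
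from $\E$ by finitely many cones and retracts. These data descend to a smooth
algebra over the Henselization of $\calo_{Y,y}$, and we restrict them along a
section. Both base changes are Tor-independent of $X$, so the vanishing of higher
self-extensions is preserved.
\end{proof}

\section{Addenda.}\label{add}

\subsection{$D$-equivalence.}

Let $X$, $X'$ be as in Theorem~\ref{equiv}. They are isomorphic outside a subset
of codimension at least $3$ in $Y$, and they are isomorphic in codimension $1$.
Let $L$ be very ample on $X$, and let $L'$ be its strict transform on $X'$.
Lemma~\ref{cone} gives pairs $(Z,L)$ and $(Z',L')$ over $C$.

In contrast with the case $r=0$, these pairs can differ in codimension $1$. For
the Atiyah flop, both sections are $T^*\mathbb P^1$, and $L'=L^{-1}$. The next two
lemmas control this difference.

\begin{lemma}\label{weyl}
We have $c_1(L')\in\mathsf Wc_1(L)$.
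\end{lemma}

\begin{proof}
The variety $Y$ is smooth along $Y_0^{reg}$, so there $X=X'=Y$ and $L=L'$. Hence
the components of the two classes in $H^2(C^{reg},\C)$ agree.

Near a general point of a leaf $S$ of codimension $2$, the space $Y$ is a
deformation of a Du Val singularity over a smooth base. By Lemma~\ref{slice}, $X$
and $X'$ are families of its crepant partial resolutions. They agree over a dense
open subset of the base. Restrict to a small disc through the origin whose other
points lie in this subset.

After a finite base change, both families have simultaneous minimal resolutions.
These resolve the same deformation. So the automorphism of $H^2$ of the resolved
central fiber, obtained by comparing them on a nearby fiber, lies in the Weyl
group \cite{Sl}. It takes the class of $L$ to that of $L'$. Both classes are
monodromy-invariant, and the first is dominant. They are therefore conjugate under
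the monodromy-invariant part of the Weyl group.
\end{proof}

Choose an affine open set $V\subset Y$ on which $Y$ is compound Du Val (smooth
points allowed), and which contains the generic points of the singular locus of
$Y_0$ that have codimension $2$ in $Y_0$. By Lemma~\ref{slice}, all crepant models
have fibers of dimension at most $1$ over $V$. A set of generators of
$H^1(X_V,L^{-1})$ defines an extension
$$
0\to\calo^{\oplus b}\to\G\to L\to0
$$
on $X_V$, and $\calo\oplus\G$ is a tilting generator \cite[\S3.2]{V}.

\begin{lemma}\label{transform}
The reflexive strict transform $\G'$ of $\G$ on $X'_V$ is a vector bundle, and
$\calo\oplus\G'$ has no higher self-extensions.
\end{lemma}

\begin{proof}
The claim is local near a closed point $z\in V$. Passing to an \'etale
neighborhood, we may assume that line bundles on $X_V$ realize all multidegrees on
the fiber over $z$. By \cite{BCHM}, $X_V\dashrightarrow X'_V$ is a composition of
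extremal flops over $V$. Flops preserve divisor class groups, also after
completion at $z$. So on each intermediate model, the curves over $z$ are
numerically independent, and each flop contracts at most one of them.

It suffices to show that one flop preserves the following property of a sheaf
$\F$: it is a vector bundle with $\calo$ as a summand and with
$H^1(\eend\,\F)=0$. Complete the target of the flopping contraction at the image
of the contracted curve. By Lemma~\ref{slice}, we get a compound Du Val
singularity. The group $H^1(\eend\,\F)$ still vanishes over this completion,
because the fibers over $V$ are at most curves.

Van den Bergh constructs a bundle $\M$ of degree $1$ on the curve such that
$\calo\oplus\M$ is tilting. He shows that its strict transform is the dual of the
corresponding bundle on the flop \cite[\S3.5, Proposition 4.3.1]{V}. By
Lemma~\ref{curves}(iii), $\F$ plus a large trivial bundle is a sum of copies of
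$\calo$ and $\M$, or of $\calo$ and $\M^*$.

Hence the transform $\F^+$ is a vector bundle, and $\eend\,\F^+$ has no higher
direct images on the target of the contraction. Its direct image agrees with that
of $\eend\,\F$, since the contraction is small. So $H^1(\eend\,\F^+)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equiv}]
Choose $a>0$ as in Proposition~\ref{charp}(iii) for $(Z,L)$. Take a general
reduction of all the data above, with $p>a\rk\G+1$. As in Subsection~\ref{lift},
lift $\B(Z,L,a)$ and $\B(Z',L',a)$ to Azumaya algebras $\B_R$ on $X_R$ and $\B'_R$
on $X'_R$. Let $\Lambda$ and $\Lambda'$ be their rings of sections. Put $R_0=R/I$
and $\Lambda_0=\Lambda/I\Lambda$. By Lemma~\ref{weyl} and
Proposition~\ref{charp}(iv), there is an $R_0$-algebra isomorphism
$$
\phi_1:\Lambda/I\Lambda\to\Lambda'/I\Lambda'.
$$
We will lift it to $R$, first locally and then globally.

Let $\eta\in\Spec R_0$ have codimension at most $2$, and pass to the strict
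Henselization of $R$ at $\eta$. We claim that there $\Lambda\cong\Lambda'$, and
that all automorphisms of $\Lambda$ and of $\Lambda_0$ over their centers are
inner. If $R_0$ is regular at $\eta$, these are matrix algebras and the claim is
clear.

Otherwise $\eta$ lies over $V$. Consider the bundle
$$
\mathcal H=\G^{\oplus ap^{n-1}}\oplus\calo^{\oplus p^{n-1}(p-a\rk\G)}
$$
of rank $p^n$, and define $\mathcal H'$ in the same way from $\G'$. By
Proposition~\ref{charp}(ii) and Lemmas~\ref{curves} and \ref{transform}, we have
$\B_R\cong\eend\,\mathcal H$ and $\B'_R\cong\eend\,\mathcal H'$. These bundles
agree in codimension $1$, so $\Lambda\cong\Lambda'$.

Moreover, $\Lambda=\End(M)$ for the reflexive module $M=H^0(\mathcal H)$. An
automorphism of $\Lambda$ comes from an isomorphism $M\cong(M\otimes J)^{**}$ with
$J$ reflexive of rank $1$. Since $M$ has a free summand, all reflexive powers of
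$J$ are summands of $M$. By the Krull--Schmidt theorem, the order of $J$ in the
class group is at most $\rk\G+1<p$. Taking determinants shows that this order
divides $p^n$. So $J$ is trivial and the automorphism is inner. The same argument
applies to $\Lambda_0$, and the claim is proved.

Call an isomorphism $\phi_m:\Lambda/I^m\Lambda\to\Lambda'/I^m\Lambda'$ {\em good}
if, \'etale locally at every such $\eta$, it lifts to an isomorphism
$\Lambda\to\Lambda'$. Units lift, so the claim shows that $\phi_1$ is good.

Suppose that $\phi_m$ is good. Choose local lifts on an \'etale cover of an open
set $V_0\subset\Spec R_0$ whose complement has codimension at least $3$. After
shrinking $V_0$, keeping this bound on the codimension, the lifts differ locally by
inner automorphisms which are trivial modulo $I^m$. The center of
$\Lambda/I^m\Lambda$ is $R/I^m$: this holds generically, and the quotient of the
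two modules is maximal Cohen--Macaulay over $R/I^m$. So the differences, taken
modulo $I^{m+1}$, define a class in
$$
H^1\bigl(V_0,(\Lambda_0/R_0)\otimes_{R_0}I^m/I^{m+1}\bigr).
$$
This group vanishes, because $I^m/I^{m+1}$ is free and $\Lambda_0/R_0$ is maximal
Cohen--Macaulay by Proposition~\ref{charp}(i). After correction by inner
automorphisms, the local lifts therefore glue to a good isomorphism $\phi_{m+1}$
over $V_0$. It extends over the complement, since both modules have depth at least
$2$ there. In the limit we obtain $\Lambda\cong\Lambda'$.

Now return to characteristic $0$ and to an \'etale neighborhood $Y'$, as in
Subsection~\ref{lift}. We get a tilting generator $\E$ on $X\times_YY'$, and a
bundle $\E'$ on $X'\times_YY'$ without higher self-extensions, such that
$\End(\E)\cong\End(\E')$. This algebra has finite global dimension, because $X$ is
smooth. Hence $\E'$ embeds $D^b_{coh}(X\times_YY')$ as an admissible subcategory of
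$D^b_{coh}(X'\times_YY')$.

We may take $Y'$ affine and irreducible, with trivial canonical bundle. The derived
category of a smooth crepant model of such a variety has no proper non-zero
admissible subcategories (\cite[\S2]{BK2}, \cite[\S5.1]{K1}). So the embedding is
an equivalence.
\end{proof}

\subsection{Examples.}

For $r=0$ and $X$ smooth, we recover the two main theorems of \cite{K1}. The case
$n=1$ is that of compound Du Val singularities in any dimension.

Next, let $Y$ be the variety of $m\times m$ matrices of rank at most $s$, with
$0<s<m$. The first $s$ coefficients of the characteristic polynomial cut out the
closure of the nilpotent orbit of Jordan type $(s+1,1^{m-s-1})$. So $Y$ is compound
symplectic at $0$. Its two Springer-type resolutions form the Grassmannian flop,
which is the standard flop when $s=1$. The equivalence in this case was found by
explicit constructions in \cite{BLV,DS}. For $s\geq2$ the sections $X_0$ are
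singular, so it is not obtained by deforming the tilting bundles of \cite{K1} from
these sections.

Finally, the class of compound symplectic singularities is closed under products,
and under passing to the total space of any flat deformation over a smooth base.
So Theorems~\ref{main} and \ref{equiv} apply to the total space of every such
deformation of a normalized nilpotent orbit closure, an affine Nakajima quiver
variety or a symplectic quotient singularity. The deformation need not be Poisson,
and the resolutions need not be simultaneous.

\end{document}
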